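# Isometric Immersions with Controlled Curvatures near the Janet Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f_0:X^m\to Y^N$ be a strictly short map from a compact Riemannian manifold. We $\delta$-approximate $f_0$ by $C^\infty$ isometric immersions with curvatures at most $40/\delta+o(1/\delta)$ for $N\ge \frac{m(m+1)}2+c$, where $c$ is an absolute constant. For $N\ge 8(m^2+m)$ we replace $40$ by the optimal constant $\sqrt{3m/(m+2)}$.

## 1. Dimension and Curvature

Let $(X^m,g)$ be a compact smooth Riemannian manifold and $(Y^N,h)$ a smooth Riemannian manifold without boundary. A smooth map $f_0:X\to Y$ is *strictly short* if $g-f_0^*h>0$. For an isometric immersion $f$, we write $curv(f)=\sup_{|v|=1}|\mathrm{II}_f(v,v)|$. Put
$$s=\frac{m(m+1)}2,\qquad \kappa_m=\sqrt{\frac{3m}{m+2}},\qquad \Xi(f_0)=\limsup_{\delta\to0}\ \delta\cdot\inf_f curv(f).$$
The infimum runs over the $C^\infty$ isometric immersions $f$ with $dist(f,f_0)\le\delta$, and equals $\infty$ if there are none.

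**1.A. Dimension Theorem.** *If $m\ge2000$ and $N\ge s+400$, then $\Xi(f_0)\le40$ for every strictly short $f_0$.*

**1.B. Sharp Curvature Theorem.** *If $m\geq 1$ and $N\ge8(m^2+m)$, then $\Xi(f_0)\le\kappa_m$ for every strictly short $f_0$.*

Using 1.B for $m<2000$, we obtain the following, with $c=3\cdot10^7$.

**1.C. Corollary.** *There is an absolute constant $c$ such that $\Xi(f_0)\le 40$ for all $m$, all $N\ge s+c$ and all strictly short $f_0$. In particular, every compact Riemannian $m$-manifold admits a $C^\infty$ isometric immersion into $\mathbb R^{s+c}$.*

A generic metric has no smooth isometric immersion, even locally, when $N<s$ [G-R 1970]. So the dimension is optimal up to the additive constant. The curvature in 1.B is optimal as well.

**1.D. Optimality Proposition.** *If $f_0$ is constant, then $\Xi(f_0)\ge\kappa_m$, and equality requires $N\ge m^2+m$.*

**1.E. Remarks on Earlier Work.** (a) For general $X$, Corollary 2.C in [Gr 2023] requires $N>s+m^2+3m-2$. It gives the constant $\kappa_{2m-1}+\Delta$, where $\Delta$ is shown to vanish from about $N=64m^2$ on. Conjecture 3.A there asks for the range $N\ge s+1$ and the constant $\kappa_m+\Delta(m,N)$, with $\Delta$ universally bounded and equal to zero for $N\ge8(m^2+m)$. Theorem 1.B proves the conjectured curvature bound in the latter range. Corollary 1.C gives a universal bound with $s+c$ in place of $s+1$. The range $s+1\le N<s+c$ is not settled here.

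(b) Without curvature control, the best general dimensions known to us are $s+2m+3$ for Riemannian targets [Gr 1986] and $\max(s+2m,\,s+m+5)$ for Euclidean ones [Gü 1990]. These results also give Euclidean embeddings. Closed surfaces immerse isometrically in $\mathbb R^4$ by [OAI 2026]. For recent local results, see [L 2026] and its references.

(c) The constant $\kappa_m$ comes from Petrunin's inequality [P 2024]. In [Gr 2022] it is approached by non-isometric immersions as $N\to\infty$, with $N$ depending on $X$.

(d) The iteration in section 2 is the one introduced for surfaces in [OAI 2026]. We extend it to all dimensions, to Riemannian targets and to nearly degenerate maps. Its treatment of mean terms goes back to [K 1978]. Spirals are from [N 1954], and the use of Clifford tori, designs and random sections of $l_4$ is from [Gr 2022]. The main new construction is in section 4, where all but boundedly many normal directions are put to use, whatever the topology of the normal bundle.

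In proving 1.A and 1.B we assume that $X$ is closed. Otherwise, extend $f_0$ and the positive form $g-f_0^*h$ to the double of $X$.

## 2. Correction of Periodic Patterns

Let $\mathcal T=f_0^*TY$ and let $\phi:X\to\mathbb R^k$ be a smooth map, whose components are called *phases*. A *periodic field* is a smooth function $U(x,t)\in\mathcal T_x$, where $t\in(\mathbb R/2\pi\mathbb Z)^k$. *Freezing* it at $(x,t)$ gives the function $y\mapsto U(x,t+d_x\phi(y))$ on $T_xX$. The *pattern* of $U$ is the family of maps
$$F:T_xX\to\mathcal T_x,\qquad F(y)=d_xf_0(y)+U(x,t+d_x\phi(y)).$$
Derivatives of frozen objects are taken in $y$. We write $[\,\cdot\,]$ for the supremum over $x,t,y$ of the derivatives of orders $\le k_0$, where $k_0$ is an absolute constant fixed in the proof below.

Given quadratic forms $B=(B_1,\dots,B_p)$ on $T_xX$ and a covector $\xi$, put
$$M_\xi(c,\beta)=\sum c_jB_j+\xi\cdot\beta,\qquad P_B(\xi)=\det(M_\xi M_\xi^*),$$
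where $c\in\mathbb R^p$, $\beta\in T_x^*X$ and the product is symmetrized. Call $\xi\ne0$ *good* if $P_B(\xi)\ne0$. This means that the $B_j$ restrict to a spanning set of quadratic forms on $\ker\xi$. It requires only $s-m$ forms, whereas freeness requires $s$.

**2.A. Correction Lemma.** *Fix $X,Y,f_0$, a Riemannian metric $b$ on $X$, and numbers $p,C$. The following holds for all sufficiently small $\eta>0$. Let $U,\nu_0,\dots,\nu_p$ be periodic fields, put $B_j=\langle\nu_j,\partial^2F\rangle$, and suppose that*

*(a) $[U]\le C$ and $[g-\eta^{8/3}b-F^*h]\le C\eta^3$;*

*(b) $[\nu_j]\le C/\eta$ and $[B_j]\le C$ for $j\ge1$, and $\max_{|\xi|=1}P_B(\xi)\ge1/C$ everywhere;*

*(c) $|\nu_0|=1$, $[\nu_0]\le C$ and $[\langle\nu_0,dF\rangle]+[B_0]\le C\eta^2$.*

*Then*
$$\Xi(f_0)\le(\sup|U|+\eta)\Big(\sup_{|v|=1}|\partial_v^2F|+\eta\Big).$$

*Proof.* Put $f_*(x)=\exp_{f_0(x)}\delta U(x,\phi(x)/\delta)$, and transport the fields $\nu_j(x,\phi(x)/\delta)$ along these geodesics. Multiply $g,b,h$ by $\delta^{-2}$, rescaling the fields so that they keep their lengths.

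As $\delta\to0$, the map $f_*$ and the fields approach their frozen versions on unit balls, uniformly and with all derivatives. By (a), $\partial^2F$ is normal up to $O(\eta^3)$. So for small $\delta$ the bounds (a)–(c) hold for $f_*$, with $\mathrm{II}$ in place of $\partial^2F$, a larger $C$ and $k_0-2$ derivatives.

Embed a neighbourhood of $f_0(X)$ isometrically in a Euclidean space, magnified in the same way, and let $\pi$ be the nearest point projection to $Y$. The local geometry is bounded uniformly in $\delta$. Denote the $C^j$-norms by $\|\cdot\|_j$. It suffices to find a smooth isometric $f$ with $\|f-f_*\|_2\le\eta^{1.2}$.

Call a pair $(f,\varepsilon)$ *$r$-admissible* if
$$\|f-f_*\|_2\le\eta^{1.2},\qquad\|f-f_*\|_r\le\varepsilon^{-100},\qquad\|g-\varepsilon^2b-f^*h\|_0\le\varepsilon^{2.01}.$$

*Claim.* For each $r\ge10^4$ there is $\bar\varepsilon(r)>0$ with the following property. If $(f,\varepsilon)$ is $r$-admissible and $\varepsilon\le\min(\bar\varepsilon(r),\eta^{4/3})$, then there is a smooth $f'$ with $\|f'-f\|_2\le\varepsilon^{0.95}$ such that $(f',\varepsilon^{1.1})$ satisfies the last two inequalities with $r+1$ in place of $r$.

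The number $\bar\varepsilon(r)$ depends only on the fixed data and on bounds as in (a)–(c) for finitely many derivatives. The case $r=10^4$ determines $k_0$. For larger $r$ these bounds are finite, and $\bar\varepsilon(r)$ may depend on $\eta$ and $\delta$. The smallness required of $\eta$ below does not depend on $r$.

Granting the claim, start from $(f_*,\eta^{4/3})$ and $r=10^4$. Iterate with $\varepsilon_{n+1}=\varepsilon_n^{1.1}$, raising $r$ by one whenever $\varepsilon_n\le\bar\varepsilon(r+1)$. The first inequality persists, because $\sum\varepsilon_n^{0.95}\le\eta^{1.2}$. For each fixed $r$, the increments are eventually at most $\varepsilon_n^{0.95}$ in $C^2$ and at most $2\varepsilon_n^{-110}$ in $C^r$. By interpolation they are summable in $C^j$ for $j\le r/200$. The limit is therefore smooth and isometric.

It remains to prove the claim.

*Step 1: smoothing.* Put
$$\ell=\varepsilon^{104/r},\qquad\lambda=\varepsilon^{-105/r},\qquad\tau=(\lambda\ell)^{-1}=\varepsilon^{1/r}.$$
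Write $T=O_\ell(a)$ if $\|T\|_j\le C_ja\ell^{-j}$ for all $j$. Only finitely many $j$ are used for a given $r$. Let $S_\ell$ be a smoothing operator at scale $\ell$, accurate to order $r$, and set
$$\tilde f=\pi\big(f_*+S_\ell(f-f_*)\big),\qquad H_0=(1-\varepsilon^{0.2})b+\varepsilon^{-2}S_\ell(g-\varepsilon^2b-f^*h).$$
The form being smoothed is $O(\varepsilon^{-100})$ in $C^{r-1}$, and $\ell^{r-2}\varepsilon^{-100}\le\varepsilon^3$. Hence $\|\tilde f-f\|_2=O(\varepsilon^3)$, $H_0=b+O_\ell(\varepsilon^{0.01})$ and
$$\|g-\varepsilon^{2.2}b-\tilde f^*h-\varepsilon^2H_0\|_0=O(\varepsilon^3).\tag{1}$$

The 2-jet of $\tilde f-f_*$ is $O_\ell(\eta^{1.2})$. Project the $\nu_j$ to the normal bundle of $\tilde f$ in $Y$ and recompute $B_j=\langle\nu_j,\mathrm{II}_{\tilde f}\rangle$. For $j\ge1$ we have $\nu_j=O_\ell(1/\eta)$, and $B_j$ changes by $O_\ell(\eta^{0.2})$. Also $\nu_0=O_\ell(1)$, $|\nu_0|=1+O(\eta^{1.2})$ and $B_0=O_\ell(\eta^{1.2})$.

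*Step 2: good phases.* Cover $X$ by $\rho$-balls, each meeting a number of others that is bounded independently of $\rho$. On each ball we take $s$ linear functions $\varphi_\alpha$ of the normal coordinates, such that the $d\varphi_\alpha^2$ form a basis in which $b$ has uniformly positive coefficients. Each differential at the centre can be chosen freely in a ball of fixed radius.

The polynomials $P_B$ of $f_*$ range in a compact set of nonzero polynomials. So a product of boundedly many bounded translates of $P_B$ and of $P_B(2\,\cdot)$ is uniformly nonzero somewhere in each such ball. Choosing the differentials one at a time, and taking $\rho$ small, we obtain $P_B(d\omega)\ge const>0$ for all the functions
$$\omega=\varphi_\alpha,\quad2\varphi_\alpha,\quad\varphi_\alpha\pm\varphi_{\alpha'}\quad(\alpha\ne\alpha')$$
on their domains. This persists for $\tilde f$ when $\eta$ is small. With a partition of unity by squares, every form $H$ near $b$ decomposes as
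$$H=\sum a_\alpha(H)^2d\varphi_\alpha^2.$$
Here $a_\alpha(H)$ is a cutoff times the square root of a uniformly positive coefficient of $H$.

*Step 3: the linearized equation.* For a field $V$ tangent to $Y$ along $\tilde f$, the variation of the induced metric is
$$\mathcal LV=2\,\mathrm{sym}\nabla\langle V,d\tilde f\rangle-2\langle V,\mathrm{II}\rangle,$$
where $\nabla$ is the connection of $\tilde f^*h$. Let $\beta^\sharp$ be the tangent field with $\langle\beta^\sharp,d\tilde f\rangle=\beta$.

Let $H=O_\ell(a)$ be supported in the domain of $\omega$. Use $M^*(MM^*)^{-1}$ to write $H=\sum c_jB_j+d\omega\cdot\beta$. Then
$$\mathcal L\Big(e^{i\lambda\omega}\big(-\tfrac12\sum c_j\nu_j+\tfrac1{2i\lambda}\beta^\sharp\big)\Big)=e^{i\lambda\omega}\big(H+\tfrac1{i\lambda}\mathrm{sym}\nabla\beta\big).$$
The remainder is $O_\ell(a\tau)$. Repeating this $3r$ times gives an amplitude $V$, linear in $H$ and supported in $\mathrm{supp}\,H$, such that
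$$V=O_\ell(a/\eta),\qquad\mathcal L(e^{i\lambda\omega}V)=e^{i\lambda\omega}\big(H+O_\ell(a\varepsilon^3)\big).\tag{2}$$

Next write $B_0=\sum c_jB_j+d\varphi_\alpha\cdot\beta$ and normalize $\nu_0-\sum c_j\nu_j$, whose length is $1+O(\eta^{0.2})$. This gives a unit normal $n_\alpha=O_\ell(1)$ with $\langle n_\alpha,\mathrm{II}\rangle=d\varphi_\alpha\cdot\beta_\alpha$ and $\beta_\alpha=O_\ell(\eta)$. For a function $a=O_\ell(1)$ supported in the domain of $\varphi_\alpha$,
$$\mathcal L\Big(e^{i\lambda\varphi_\alpha}a\big(n_\alpha+\tfrac1{i\lambda}\beta_\alpha^\sharp\big)\Big)=\tfrac2{i\lambda}e^{i\lambda\varphi_\alpha}\,\mathrm{sym}\nabla(a\beta_\alpha),$$
and the amplitude on the right is $O_\ell(\eta\tau)$. Correcting by (2), we get a linear differential operator $N_\alpha$ with
$$N_\alpha a=an_\alpha+O_\ell(\tau),\qquad\mathcal L(e^{i\lambda\varphi_\alpha}N_\alpha a)=O(\varepsilon^3).$$

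*Step 4: the quadratic term.* Taylor's formula gives
$$\pi(\tilde f+V)^*h=\tilde f^*h+\mathcal LV+\mathcal Q(V,V)+O(\|V\|_1^3).$$
Here $\mathcal Q(V,V)-|dV|^2$ consists of terms $V\otimes dV$ and $V\otimes V$ with coefficients $O_\ell(1)$. For $H=O_\ell(1)$ near $b$, put
$$v=\sqrt2\,\varepsilon\lambda^{-1}\,\mathrm{Re}\sum e^{i\lambda\varphi_\alpha}N_\alpha a_\alpha(H).$$
Then $\mathcal Lv=O(\varepsilon^3)$ and
$$\mathcal Q(v,v)=\varepsilon^2\big(H+\tau\mathcal R(H)\big)+\mathrm{Re}\sum_\omega e^{i\lambda\omega}H_\omega,\qquad H_\omega=O_\ell(\varepsilon^2),$$
where $\omega$ runs over the functions $2\varphi_\alpha$ and $\varphi_\alpha\pm\varphi_{\alpha'}$.

The remainder $\mathcal R$ is a quadratic differential expression in the $a_\alpha(H)$. It satisfies $\mathcal R(H)=O_\ell(1)$, and $\mathcal R(H)-\mathcal R(H')=O_\ell(a)$ whenever $H-H'=O_\ell(a)$. Thus $3r$ iterations of $H\mapsto H_0-\tau\mathcal R(H)$, starting from $H_0$, yield an $H$ with $H+\tau\mathcal R(H)=H_0+O(\varepsilon^3)$.

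For this $H$, use (2) to find a real field $v'$ with $\mathcal Lv'$ cancelling the oscillating sum up to $O(\varepsilon^3)$. Since $1/\eta\le\varepsilon^{-3/4}$,
$$\|v\|_j=O(\varepsilon\lambda^{j-1}),\qquad\|v'\|_j=O(\varepsilon^{5/4}\lambda^j).$$
Let $f'=\pi(\tilde f+v+v')$. By (1) and $\lambda\le\varepsilon^{-0.0105}$, we obtain for small $\varepsilon$
$$\|g-\varepsilon^{2.2}b-f'^*h\|_0=O(\varepsilon^{9/4}\lambda)\le\varepsilon^{2.211},$$
$$\|f'-f\|_2=O(\varepsilon\lambda)\le\varepsilon^{0.95},\qquad\|f'-f_*\|_{r+1}=O(\lambda^{r+1})\le\varepsilon^{-110}.$$
These are the inequalities of the claim. QED.

## 3. Staggered Spirals and the Sharp Constant

A nonclosed 1-form can be approximated by differentials only on small pieces of $X$. The next lemma allows this for many forms at once, with few overlaps.

**3.A. Staggering Lemma.** *Given $J$ and $\sigma>0$, there are open sets $O_{ja}\subset X$, $1\le j\le J$, $0\le a\le m$, such that*

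- *for each $j$, the sets $O_{j0},\dots,O_{jm}$ cover $X$;*
- *each $O_{ja}$ is a finite union of pieces of diameter $<\sigma$ with disjoint closures;*
- *no point lies in more than $m$ of the $O_{ja}$ with $a\ge1$.*

*Proof.* Take $J$ fine smooth triangulations in general position. Their skeleta of codimensions $a_1,\dots,a_J$ have no common point if $\sum a_j>m$, and the same holds for small neighbourhoods of these skeleta. In the $j$-th triangulation, cover the vertices, then the remaining parts of the edges, and so on, by thin neighbourhoods with disjoint closures in each dimension. Let $O_{ja}$ be the union of those used in codimension $a$. At each point $x$ we have $\sum_j\max\{a:x\in O_{ja}\}\le m$. QED.

We denote by $\chi_{ja}$ smooth functions supported in $O_{ja}$ with $\sum_a\chi_{ja}^2=1$.

**3.B. Frame Lemma.** *Consider a Euclidean vector bundle of rank $\ge p+m$ over a manifold. Let $C_1,\dots,C_k$ be compact sets contained in a finite union $\Delta$ of $m$-dimensional submanifolds, with no point in more than $p$ of them. Then there are smooth sections $u_j$ with $\langle u_j,u_l\rangle=\delta_{jl}$ near $C_j\cap C_l$.*

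*Proof.* Suppose that $u_1,\dots,u_{k-1}$ have been constructed. Choose neighbourhoods $N_j\supset C_j$ with the same multiplicity bound, on whose intersections these sections are orthonormal. At $x\in\Delta\cap N_k$, the $u_j$ with $j<k$ and $x\in N_j$ span a subspace of codimension $>m$. A generic section $u$ avoids all these subspaces. Let $\beta_j$ be cutoffs supported in $N_j$ and equal to $1$ near $C_j$. Then $u-\sum_{j<k}\beta_j\langle u,u_j\rangle u_j$ does not vanish on $C_k$, and we normalize it there. QED.

**3.C. Design Lemma.** *The polynomial $|z|^4$ on $\mathbb C^m$ is a sum of $J$ fourth powers of real linear forms, where $2J+4m+1\le8(m^2+m)$ and $J\le(3+o(1))m^2$.*

*Proof* (compare [BH 2016]). Let $q\ge m-1$ be a prime power or $1$, and let $Q=q^2+q+1$. By Singer's theorem [S 1938], there are $n_1,\dots,n_m\in\mathbb Z/Q$ with distinct differences. Therefore
$$2|z|^4=\sum_j|z_j|^4+\frac1Q\sum_{t\in\mathbb Z/Q}\Big|\sum_jz_je^{2\pi in_jt/Q}\Big|^4.$$
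Since $|u|^4=\frac89\sum_{l=0}^2(\mathrm{Re}\,e^{2\pi il/3}u)^4$, we may take $J=3(Q+m)$.

With the least possible $q$, the inequality $6Q+10m+1\le8(m^2+m)$ is checked directly for $2\le m\le48$. For larger $m$ it holds because $[x,9x/8]$ contains a prime for $x\ge48$ [Br 1932]. The prime number theorem gives $q\sim m$. For $m=1$ take $J=3$. QED.

**3.D. Proof of 1.B.** We use only $N\ge2J+4m+1$. Put $b=g-f_0^*h$, embed the bundle $(TX,b)$ isometrically in $X\times\mathbb R^{2m}$, and restrict the forms of 3.C. After scaling we obtain smooth 1-forms $\alpha_j$ with
$$\sum\alpha_j^4=\kappa_m^2\,b^2.\tag{3}$$
Put $r_j=|\alpha_j|_b^2/m$. Applying the fibrewise Laplacian to (3) once and twice gives
$$\sum r_j\alpha_j^2=b,\qquad\sum r_j^2=1.$$
The $\alpha_j^2$ span all quadratic forms. Indeed, polarizing (3) shows that $\sum\langle T,\alpha_j^2\rangle^2$ is a positive multiple of $(\mathrm{tr}\,T)^2+2|T|^2$.

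Given $\eta$, apply 3.A with $\sigma$ small. On each piece of $O_{ja}$ take a function, linear in local coordinates, whose differential at one point of the piece has $b$-length $\sqrt m$ and is parallel to $\alpha_j$. We obtain phases $\phi_{ja}$ with bounded differentials on $\mathrm{supp}\,\chi_{ja}$, and there
$$r_jd\phi_{ja}^2=\alpha_j^2+O(\eta^3).$$

Choose an injective bundle map $L:TX\to\mathcal T$ within $\eta^3$ of $df_0$; a generic one will do, as $N\ge2m$. Apply 3.B in $(\mathrm{im}\,L)^\perp$ to the set $X$ and to two copies of each $\mathrm{supp}\,\chi_{ja}$. The multiplicity is at most $2(J+m)+1$. We get sections $\nu_0,u_{ja},u'_{ja}$. Put
$$\nu_j=\sum_a\chi_{ja}(\cos t_{ja}\,u_{ja}+\sin t_{ja}\,u'_{ja}),\qquad U=(1-\eta^{8/3})^{1/2}\sum r_j\nu_j.$$
Then $|U|\le1$, $B_0=0$ and $\langle\nu_0,dF\rangle=O(\eta^3)$. Moreover
$$F^*h=g-\eta^{8/3}b+O(\eta^3),\qquad B_j=-\alpha_j^2+O(\eta^2),\qquad|\partial_v^2F|^2\le\kappa_m^2+O(\eta^3)$$
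for $g$-unit $v$. The frozen derivatives obey bounds independent of $\eta$. Apply 2.A and let $\eta\to0$. QED.

**3.E. Proof of 1.D.** Suppose that $\kappa=\Xi(f_0)$ is finite. Magnify nearly optimal immersions by $1/\delta$ at an interior point and pass to a limit. We get a $C^{1,1}$ isometric immersion $F$ of $\mathbb R^m$ into the closed unit ball of $\mathbb R^N$, with $|\partial_v^2F|\le\kappa$ almost everywhere for unit $v$.

Now average as in [P 2024]. The mean of $|\partial_v^2F|^2$ over unit $v$ is $(|\Delta F|^2+2|\partial^2F|^2)/(m(m+2))$. Let a bar denote the mean over a large ball. Integration by parts gives, up to $o(1)$,
$$\overline{\langle F,\Delta F\rangle}=-m,\qquad\overline{|\partial^2F|^2}=\overline{|\Delta F|^2}.$$
Consequently
$$0\le\overline{|\Delta F+mF|^2+m^2(1-|F|^2)}\le m^2(\kappa^2/\kappa_m^2-1)+o(1),$$
and so $\kappa\ge\kappa_m$.

If $\kappa=\kappa_m$, a limit of translates of $F$ satisfies $\Delta F=-mF$ and $|F|=1$, and hence is smooth. By the Gauss equation, $\langle F_{ij},F_{kl}\rangle$ is symmetric in all its indices. The mean of $|\partial_v^2F|^2$ is then $\kappa_m^2$, which forces $|\partial_v^2F|=\kappa_m$ for all unit $v$. So $\langle F_{ij},F_{kl}\rangle$ is constant and positive definite on symmetric matrices, and the second derivatives span $s$ dimensions.

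Differentiation gives $\langle F_{ijk},F_{lr}\rangle=-\langle F_{klr},F_{ij}\rangle$. Applying this along the cycle of pairs $lr,\ ij,\ kl,\ ri,\ jk,\ lr$ changes the sign five times. Thus the third derivatives are orthogonal to the second ones. One more differentiation shows that $\langle F_{ijk},F_{lrt}\rangle$ is symmetric in all its indices.

At a fixed point, define $A_vT=\partial_v\sum T_{ij}F_{ij}$ for symmetric $T$. Then $A_v^*A_u=A_u^*A_v$ and
$$\sum_k|A_{e_k}T|^2=m\Big|\sum T_{ij}F_{ij}\Big|^2.$$
Following [M 1977], take $v$ with $A_v$ of maximal rank, and let $T\in\ker A_v$. Maximality gives $A_uT\in\mathrm{im}\,A_v$ for every $u$, while $A_v^*A_uT=0$. Hence all $A_uT$ vanish, and $T=0$. The third derivatives therefore span at least $s$ more dimensions, and $N\ge2s$. QED.

## 4. Filling the Normal Bundle

We prove 1.A. The main part of the pattern is a Clifford torus of dimension about $m^2/5$, which controls the curvature. A weak perturbation in the unused normal directions supplies the quadratic forms needed for 2.A(b). Put
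$$n=7m,\quad K=\lfloor m^2/5\rfloor,\quad\bar K=K+120,\quad R=\bar K^{-1/2},\quad K'=N-\bar K-2m-1.$$

**4.A. General Position.** Let $\mathcal A$ be a real algebraic manifold and let $\Sigma\subset\mathbb R^k\times\mathcal A$ be semialgebraic. Let $y$ range over countably many smooth images of manifolds of dimension $\le P$ in $\mathbb R^k$.

*If each fibre $\Sigma_y$ has codimension $>P$, then almost every point of $\mathcal A$ lies in none of these fibres.*

Indeed, a cylindrical decomposition of $\Sigma$ covers their union by countably many Lipschitz images of subsets of $\mathbb R^{\dim\mathcal A-1}$. Below, $y$ lists the matrix entries of the relevant linear data in local trivializations.

**4.B. Lemma on Squares.** *(i) Let $m-16\le k\le m$. The $K$-tuples of covectors on $\mathbb R^k$ whose squares have rank $\le K-26$ form a set of codimension $>5m$.*

*(ii) Let $W$ be a space of quadratic forms on $\mathbb R^m$ whose restriction to some hyperplane has dimension $\ge d$, where $K'\ge s-m-d+114$. The $K'$-tuples of covectors whose squares, together with $W$, admit no good covector form a set of codimension $\ge13m$.*

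*Proof.* Consider an $r$-dimensional space of quadrics on $\mathbb R^k$ whose nonzero elements all have rank $\ge2r$. The gradients of a basis are dependent on a set of dimension at most $(r-1)+(k-2r)$. So the common zero set has codimension $\ge r$. On the other hand, the quadrics of rank $<2r$ depend on at most $2rk$ parameters.

It follows that, given an $e$-dimensional semialgebraic family of $r$-dimensional spaces of quadrics, the $l$-tuples of points annihilated by one of these spaces, or by a nonzero quadric of rank $<2r$, have codimension at least
$$\min(rl-e,\ l-2rk).\tag{4}$$

(i) Put $r=\lfloor k/5\rfloor$ and $s_k=k(k+1)/2$. Extend the tuple by arbitrary covectors to length $l=s_k-r+26$. The squares then have rank $\le s_k-r$, so an $r$-dimensional space of quadrics annihilates the tuple. With $e=r(s_k-r)$, the bound (4) is at least $\min(26r,k^2/10)>5m$.

(ii) Put $r=\lfloor m/8\rfloor$. Fix a countable dense set of covectors $\xi$ for which $\dim W|_{\ker\xi}\ge d$. For a bad tuple and each such $\xi$, there is a nonzero $T_\xi\in S^2(\ker\xi)$ annihilating $W$ and all the squares. As a quadric on covectors, $T_\xi$ vanishes on the tuple and has $\xi$ in its kernel. It lies in a space of dimension $\le s-m-d$ which does not depend on the tuple.

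If $r$ of the $T_\xi$ are independent, we use (4) with $e=r(s-m-d)$, for countably many families. Otherwise their span has dimension $<r$. The kernels of its nonzero elements form a closed dense set, hence cover $\mathbb R^m$, and so one of these elements has rank $<r$. In both cases the codimension is at least $\min(114r,\,K'-m^2/4)\ge13m$. QED.

To use 4.A, we need almost isometric maps whose differentials stay near a fixed set of dimension $O(m)$.

**4.C. Thin Approximation Lemma.** *Let $b$ be a metric on $X$. There is a compact set $\mathcal K$ of $b$-isometric linear maps $\Lambda:T_xX\to\mathbb R^n$, $x\in X$, such that*

- *$\mathcal K$ is a finite union of smooth images of compact manifolds with corners of dimension $\le5m$;*
- *for each $\sigma>0$ there is a smooth $\psi:X\to\mathbb R^n$ with every $d_x\psi$ within $\sigma$ of $\mathcal K_x$.*

*Proof.* Write $b=\sum_{j=1}^{2m}\alpha_j^2$, embedding $TX$ as in 3.D. Let $\Delta$ be the set of arrays $\beta_{ja}\in[0,1]$, $1\le j\le2m$, $1\le a\le m$, with at most $m$ nonzero entries. Put $\beta_{j0}=1$. Apply 3.B to two copies of each set $\{\beta_{ja}=1\}\subset\Delta$. The multiplicity is at most $6m$, so we obtain functions $u_{ja}(\beta),u'_{ja}(\beta)\in\mathbb R^{7m}$.

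Let $\mathcal K$ consist of the maps $\sum_j\alpha_j(x)v_j$, where $\beta\in\Delta$ and $v_j$ is a unit vector in the span of those $u_{ja}(\beta),u'_{ja}(\beta)$ for which $\beta_{ja}=1$. If $k\le m$ entries with $a\geq 1$ are prescribed to be $1$, the parameters $x,\beta,(v_j)$ contribute $m+(m-k)+(2m+2k)\le5m$ dimensions.

By 3.A, choose phases with $d\phi_{ja}$ close to $\alpha_j$ on $\mathrm{supp}\,\chi_{ja}$. For $a\ge1$ choose cutoffs $\beta_{ja}(x)$ supported in $O_{ja}$ and equal to $1$ on $\mathrm{supp}\,\chi_{ja}$. Then $\beta(x)\in\Delta$, and for large $\mu$ we can take
$$\psi=\mu^{-1}\sum\chi_{ja}\big(\cos(\mu\phi_{ja})\,u_{ja}(\beta)+\sin(\mu\phi_{ja})\,u'_{ja}(\beta)\big).$$
QED.

**4.D. The Circles.** Take a generic map $(\theta_0,\dots,\theta_{14}):X\to\mathbb R^{15}$ and let $V_x$ be the span of the $d_x\theta_a$. By jet transversality, $\dim V_x=15$ outside a 14-dimensional submanifold $Z$, on which $\dim V_x=14$.

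The 120 *auxiliary phases* $\phi_k$, $K<k\le\bar K$, are the functions $\theta_a$ and $\theta_a+\theta_{a'}$, $a<a'$. Scale the $\theta_a$ down so that
$$b=g-f_0^*h-R^2\sum_{k>K}d\phi_k^2>0,\qquad R^2\sum_{k>K}|d\phi_k|^4\le1.$$
Take $\mathcal K$ from 4.C for this $b$. We choose an isometric linear map $\Gamma=(\gamma_1,\dots,\gamma_K):\mathbb R^n\to\mathbb R^K$ with the following properties.

$\bullet_1$ $\ \bar K\sum\gamma_k(u)^4\le39^2|u|^4$ for all $u$.

$\bullet_2$ The forms $\gamma_1,\dots,\gamma_n$ are independent.

$\bullet_3$ For every $\Lambda\in\mathcal K_x$, the squares of the $\gamma_k\Lambda$ have rank $\ge K-25$ on some hyperplane $H$ of the annihilator $V_x^\perp\subset T_xX$.

Let $G$ be a standard Gaussian $K\times n$ matrix and $\Gamma=G(G^*G)^{-1/2}$. By the Chevet–Gordon inequalities and Gaussian concentration [DS 2001], with probability at least $1-2e^{-2}$,
$$\|G\|_{l_2\to l_4}\le(3K)^{1/4}+\sqrt n+2,\qquad\min_{|u|=1}|Gu|\ge\sqrt K-\sqrt n-2.$$
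For $m\ge2000$ these bounds imply $\bullet_1$. Property $\bullet_2$ holds almost surely.

For fixed $\Lambda$ and $H$, the map $\Gamma\mapsto\Gamma\Lambda|_H$ is a fibration onto the Stiefel manifold of isometric maps $H\to\mathbb R^K$. The rank condition is $GL(H)$-invariant. By polar decomposition, its codimension in this Stiefel manifold is the same as in 4.B(i). Hence $\bullet_3$ holds almost surely by 4.A.

For $\Lambda\in\mathcal K_x$ put $\zeta_k=\gamma_k\Lambda/R$ for $k\le K$ and $\zeta_k=d_x\phi_k$ for $k>K$. We freeze functions of $(x,t)$, $t\in(\mathbb R/2\pi\mathbb Z)^{\bar K}$, by substituting $t+\zeta(y)$ for $t$. Let
$$z=(Re^{it_k})_k\in\mathbb C^{\bar K},$$
and let $z'$ consist of its first $n$ components. By $\bullet_2$, $dz'$ is injective. The space $W_0=\mathrm{span}\{\zeta_k^2\}$ contains $S^2V_x$ and all components of $\partial^2z$.

**4.E. The Weak Field.** Choose a rank $m$ subbundle $E'$ of a trivial Euclidean bundle such that $E'\oplus TX$ is stably isomorphic to $\mathcal T$. It will carry the topology of the normal bundle.

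Let $D$ be a generic symmetric endomorphism of $E'$. An eigenvalue of multiplicity $\mu$ occurs in codimension $\mu(\mu+1)/2-1$. So all multiplicities are at most $\sqrt{2m+2}$, and at most $5$ over $Z$.

Denote by $\vartheta_a$ the coordinate $t_k$ belonging to the phase $\theta_a$, and put
$$\Theta=\vartheta_0\,\mathrm{Id}+\sum_{a=1}^{14}\big(\cos\vartheta_a\,D^{2a-1}+\sin\vartheta_a\,D^{2a}\big).$$
Take constant real matrices $A_1,A_2$ and constant vectors $q_1,\dots,q_{K'}$. Let $e_j$ be the orthogonal projection of $A_jz'$ to $E'_x$. Define $w=(w',w'')\in E'_x\oplus\mathbb R^{K'}$ by
$$w'=\sin\Theta\;e_1+\sin2\Theta\;e_2,\qquad w''_k=\tfrac12\langle q_k,z'\rangle^2.$$

The metric induced by $w$ can be absorbed by the circles.

**4.F. Absorption Lemma.** *There is a smooth periodic function $\Pi(x,t)\in\mathbb C^{\bar K}$, independent of the main covectors $\zeta_1,\dots,\zeta_K$, such that $|dw|^2=\mathrm{sym}\langle dz,d\Pi\rangle$.*

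*Proof.* For $e=\langle q_k,z'\rangle$ we have $(d(e^2/2))^2=de\cdot d(e^3/3)$, which has the required form.

Put $a_j(u)=\sin ju$ and $M_{jl}(u)=2\int_0^ua_ja_l'$ for $j,l=1,2$. These functions are periodic, and $M_{jl}+M_{lj}=2a_ja_l$. Computing in an eigenbasis of $D(x)$, which is constant after freezing, we find
$$|dw'|^2=\sum_{j,l}\mathrm{sym}\big\langle de_j,\,d(M_{jl}(\Theta)e_l)\big\rangle+\Big|\sum_ja_j'(\Theta)\,d\Theta\,e_j\Big|^2.$$
The first sum has the required form, because $e_j$ is linear in $z$.

The last term is a combination of the $d\theta_a\cdot d\theta_{a'}$, and hence of the auxiliary $\zeta_k^2$, with smooth periodic coefficients. Finally, $c\,\zeta_k^2=R^{-2}\,\mathrm{sym}\langle dz_k,d(cz_k)\rangle$ for every real function $c$, since $\langle dz_k,z_k\rangle=0$. QED.

**4.G. Spanning Lemma.** *One can choose $A_1,A_2$ and the $q_k$ so that, for all $\Lambda\in\mathcal K$ and all $t$, the space $W_0$ and the components of $\partial^2w$ together admit a good covector.*

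*Proof.* The data depend on $\Lambda$, on $t_1,\dots,t_n$ and on the $\vartheta_a$, that is, on at most $P=12m+15$ parameters. Fix their values. Take $H$ from $\bullet_3$, so that $k=\dim H\ge m-16$, and take $\xi\notin V_x$ with $H=V_x^\perp\cap\ker\xi$. Put
$$\epsilon=\cos\Theta\;de_1+2\cos2\Theta\;de_2:\ T_xX\to E'_x.$$
The functions $\cos u$ and $\cos2u$ have no common zero, and $dz'$ is injective. So $(A_1,A_2)\mapsto\epsilon|_H$ is a linear surjection onto $\mathrm{Hom}(H,E'_x)$.

Write $d\Theta(v)=p_v(D)$ using the formula defining $\Theta$. The polynomials $p_v$ have degree $\le28$ and form a space $\mathcal P$ of dimension $\dim V_x\ge14$. This space contains $1$ if $x\notin Z$. Since $\xi\notin V_x$, all of $\mathcal P$ is obtained from vectors $v\in\ker\xi$.

For $c\in E'_x$ we have
$$\langle c,\partial^2w'\rangle\equiv2\omega_c\pmod{W_0},\qquad\omega_c(v,v)=\langle\epsilon v,p_v(D)c\rangle.$$
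The form $\omega_c$ vanishes on $H$, and $2\omega_c(v,u)=\langle\epsilon u,p_v(D)c\rangle$ for $u\in H$. So if $\omega_c$ vanishes on $\ker\xi$, then $c$ belongs to
$$\mathcal N=\{c:\ \mathcal P(D)c\perp\epsilon(H)\}.$$

We claim that $\dim\mathcal N\le140$ outside a set of pairs $(A_1,A_2)$ of codimension $>P$. The existence of $c\in\mathcal N$ with $\dim\mathcal P(D)c\ge14$ has codimension at least $14k-m>P$. If there is no such $c$, each vector of $\mathcal N$ is killed by a nonzero polynomial in $D$ of degree $\le28$. It therefore lies in a sum of at most 28 eigenspaces. There are finitely many such sums, so $\mathcal N$ is contained in one of them, say $S$.

For $x\in Z$ we have $\dim S\le140$, and the claim follows. For $x\notin Z$ we have $\mathcal N\subset S\cap\epsilon(H)^\perp$ and $\dim S\le28\sqrt{2m+2}<0.89m$. This intersection has dimension $\ge141$ only in codimension at least $141(k-\dim S+141)>P$. This proves the claim.

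Let $W$ be the span of $W_0$ and the components of $\partial^2w'$. Its restriction to $H$ has dimension $\ge K-25$. The $\omega_c$ vanish on $H$ and span at least $m-140$ dimensions on $\ker\xi$. By 4.A we can thus fix $A_1,A_2$ so that, for all parameter values, $W$ has dimension at least
$$d=K+m-165$$
on some hyperplane.

Finally, $\partial^2w''_k\equiv\langle q_k,dz'\rangle^2$ modulo $W_0$, and $q_k\mapsto\langle q_k,dz'\rangle$ is onto $T_x^*X$. Since
$$K'-(s-m-d)=N-s-286\ge114,$$
4.B(ii) and 4.A provide the $q_k$. QED.

By compactness, the conclusion of 4.G holds with a uniform lower bound on $\max_{|\xi|=1}P_B$ for all $\Lambda$ in a neighbourhood of $\mathcal K$. Nothing chosen so far depends on $\eta$.

**4.H. Proof of 1.A.** Given a small $\eta$, take $\psi$ from 4.C with $\sigma=\eta^3$, and define the main phases by
$$\phi_k=(1-\eta^{8/3})^{1/2}\gamma_k\psi/R,\qquad k\le K.$$
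Choose an injective $L:TX\to\mathcal T$ within $\eta^3$ of $df_0$. Since $N-m\ge2\bar K+m$, there is an orthogonal splitting $\mathcal T=E_0\oplus\mathbb C^{\bar K}$ with $\mathrm{im}\,L\subset E_0$. The bundle map
$$\hat L=(L,R\,d\phi):TX\to E_0\oplus\mathbb R^{\bar K}$$
induces the metric $g-\eta^{8/3}b+O(\eta^3)$.

The bundle $(\mathrm{im}\,\hat L)^\perp$ has rank $m+K'+1>m$ and is stably isomorphic to $E'$. Hence there is a bundle isometry
$$\iota:E'\oplus\mathbb R^{K'}\oplus\mathbb R\to(\mathrm{im}\,\hat L)^\perp.$$
Let $\Phi(e,u)=\big(e,(Re^{iu_k/R})_k\big)$. This is a fibrewise isometric immersion $E_0\oplus\mathbb R^{\bar K}\to\mathcal T$. Define the periodic field
$$U=\Phi\big((0,Rt)+\eta\,\iota w\big)-\tfrac12\eta^2\Pi.$$
Its pattern is
$$F=\Phi\circ\Psi-\tfrac12\eta^2\Pi+(df_0-L),\qquad\Psi(y)=(0,Rt)+\hat Ly+\eta\,\iota w.$$
After freezing, $L$, $d\psi$, $\iota$ and the splitting enter only as linear maps of bounded norm. The estimates below therefore hold for all frozen derivatives, with constants independent of $\eta$.

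Since $\iota w\perp\mathrm{im}\,\hat L$, Lemma 4.F gives
$$F^*h=\hat L^*\hat L+\eta^2|dw|^2-\eta^2\,\mathrm{sym}\langle dz,d\Pi\rangle+O(\eta^3)=g-\eta^{8/3}b+O(\eta^3).$$
This is 2.A(a). Next,
$$\partial^2F=\partial^2\Phi(d\Psi,d\Psi)+\eta\,d\Phi(\iota\,\partial^2w)+O(\eta^2),$$
where the first term is normal to $\Phi$. Evaluating at $\Psi$, we take the following fields.

- The radial unit vectors of the $\bar K$ circles. They give the forms $-R\,d\phi_k^2+O(\eta)$.
- The vectors $\eta^{-1}d\Phi(\iota c)$, where $c$ runs over a fixed finite spanning set of sections of $E'\oplus\mathbb R^{K'}$. They give the forms $\langle c,\partial^2w\rangle+O(\eta)$.
- The vector $\nu_0=d\Phi(\iota(0,0,1))$. It satisfies $\langle\nu_0,dF\rangle=O(\eta^2)$ and $B_0=O(\eta^2)$.

The first two families satisfy 2.A(b) by 4.G, and $\nu_0$ satisfies 2.A(c). Finally $|U|\le1+O(\eta)$, and for $g$-unit $v$, by $\bullet_1$,
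$$|\partial_v^2F|^2=R^2\sum_kd\phi_k(v)^4+O(\eta)\le39^2+1+O(\eta).$$
For small $\eta$, Lemma 2.A gives $\Xi(f_0)\le40$. QED.

## 5. Perspective and Problems

**5.A. The Additive Constant.** Lemma 2.A needs only $s-m+1$ normal directions, which corresponds to $N=s+1$. The remaining dimensions are spent on the auxiliary circles and on the rank drops allowed in 4.B and 4.G. We do not know how to remove this loss. Thus the bound $N\ge s+1$ in Gromov's conjecture remains open, and we do not address its clause on subfree maps.

**5.B. The Threshold for the Sharp Constant.** Let $N(m)$ be the least dimension from which on $\Xi(f_0)\le\kappa_m$ for all $X$, $Y$ and strictly short $f_0$. By 1.D, 3.C and 3.D,
$$m^2+m\le N(m)\le(6+o(1))m^2.$$
The lower bound shows that a universal constant is reached in about half the dimension needed for the sharp one. In particular, the error term in the conjecture cannot vanish for $s+1\le N<2s$. Is $N(m)\sim m^2$?

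## 6. References

[BH 2016] B. Bodmann, J. Haas, *Achieving the orthoplex bound and constructing weighted complex projective 2-designs with Singer sets*, Linear Algebra Appl. 511.

[Br 1932] R. Breusch, *Zur Verallgemeinerung des Bertrandschen Postulates*, Math. Z. 34.

[DS 2001] K. Davidson, S. Szarek, *Local operator theory, random matrices and Banach spaces*, Handbook of the Geometry of Banach Spaces I.

[Gr 1986] M. Gromov, *Partial Differential Relations*, Springer.

[Gr 2022] M. Gromov, *Curvature, Kolmogorov diameter, Hilbert rational designs and overtwisted immersions*, arXiv:2210.13256.

[Gr 2023] M. Gromov, *Isometric immersions with controlled curvatures*, J. Assoc. Math. Res. 1; arXiv:2212.06122.

[G-R 1970] M. Gromov, V. Rokhlin, *Embeddings and immersions in Riemannian geometry*, Uspekhi Mat. Nauk 25:5.

[Gü 1990] M. Günther, *Isometric embeddings of Riemannian manifolds*, Proc. ICM Kyoto.

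[K 1978] A. Källén, *Isometric embedding of a smooth compact manifold with a metric of low regularity*, Ark. Mat. 16.

[L 2026] Z. Long, *Smooth local isometric embeddings in dimension four*, arXiv:2611.10598.

[M 1977] J. D. Moore, *Submanifolds of constant positive curvature I*, Duke Math. J. 44.

[N 1954] J. Nash, *$C^1$ isometric imbeddings*, Ann. of Math. 60.

[OAI 2026] OpenAI, *Smooth isometric immersions of closed surfaces into Euclidean four-space*, preprint, github.com/openai/math.

[P 2024] A. Petrunin, *Gromov's tori are optimal*, Geom. Funct. Anal. 34; arXiv:2304.00886.

[S 1938] J. Singer, *A theorem in finite projective geometry and some applications to number theory*, Trans. Amer. Math. Soc. 43.
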